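# The Field Size of Maximally Recoverable Locally Repairable Codes with Growing Locality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linear maximally recoverable locally repairable codes (MR-LRCs) with $g$ local groups are considered when the locality $r$ grows with $g$, as it must if the rate is to approach one. The construction of Martínez-Peñas and Kschischang then uses fields of superpolynomial size, roughly $g^r$, whereas the published lower bounds for one local parity per group are at most quadratic in the length. It is shown that superpolynomial fields are necessary. For rates bounded away from zero and $g^{\Omega(1)}$ global parities, the smallest field size is $g^{(1+o(1))r}$ when $r=(\log g)^{o(1)}$, and $g^{\Theta(r)}$ when $r=O(\log g/\log\log g)$. For all larger localities it is at least $g^{\Omega(\log g/\log\log g)}$. The lower bounds hold for any local distances and in any characteristic, and extend to maximum sum-rank distance codes.

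## I. Introduction

Distributed storage systems need to rebuild a failed node quickly, and also to survive rare events in which many nodes fail together. *Locally repairable codes* (LRCs) [2] serve both purposes. The nodes are split into $g$ local groups, inside which $\delta-1$ erasures are repaired from $r$ nodes, and $h$ global parities are added. An LRC is *maximally recoverable* (MR), or *partial MDS*, if it corrects every erasure pattern that this layout does not rule out [3], [4]. The cost of this property is the field size.

Martínez-Peñas and Kschischang [1] obtained MR-LRCs over fields of size about $\max\{g,r+\delta\}^r$ from maximum sum-rank distance (MSRD) codes. The exponent was later lowered to $\min\{r,h\}$ [5], [6], and further constructions for few global parities appear in [4], [7]. For many local groups and $h$ much larger than $r$, the size $g^r$ has not been improved. A rate close to one requires $r\to\infty$, and then $g^r$ is superpolynomial in the length $n$.

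Much less is known in the other direction. For $h\le g$, Gopi, Guruswami and Yekhanin [8] proved the lower bound $\Omega_{h,\delta}(n(r+\delta-1)^{\min\{\delta-1,h-2\}})$, which is still the bound reported in the survey [9]. For $\delta=2$ it is at most of order $nr$. The bounds for MSRD codes in [10], [11] are likewise linear in $g$ when the base field and $r$ are fixed.

In this work we complement the main theorem of [1] with lower bounds that are uniform in the locality. For $h=g^{\Omega(1)}$, they give the following.

1) The exponent $r$ in [1] is asymptotically optimal for all $r=(\log g)^{o(1)}$.

2) It is optimal up to a constant factor for all $r=O(\log g/\log\log g)$. In particular, there are parameters with one local parity per group and rate tending to one for which the smallest field size is $n^{\Theta(\log n/\log\log n)}$.

3) The same bounds hold for linear MSRD codes over every base field.

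The idea is to factor out random differences of parity-check columns until a space of small dimension is left. Suppose that the direction of a difference has entropy $\lambda\log g$ in that space. General position forces $\lambda\log g\lesssim\log|\mathbb F|$. The quotient map carries about $\lambda\log g$ bits per dimension removed. However, it can be described with about $(\lambda-1)\log g$ bits per dimension, plus at most $2\log|\mathbb F|$ bits per local group. Hence $2\log|\mathbb F|\gtrsim r\log g$. A descent on spaces of linear maps then removes the factor $2$. The entropies must be compared at about $r$ different scales, and a bound on the number of superregular matrices keeps these scales close enough for $r$ to grow.

Section II reduces the problem to geometry, and Section III states the results. Section IV studies points in general position. Sections V and VI contain the two parts of the main proof. Section VII gives comparisons, and Section VIII lists what remains open.

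### Notation

We write $\log$ for the logarithm in base $2$, $H$ for entropy and $\langle\cdot\rangle$ for linear span. A *point* is a one-dimensional subspace. Vectors or points in $\mathbb F^d$ are in *general position* if any $d$ or fewer of them are independent. A matrix is *superregular* if all its square submatrices are invertible. For a space $\mathcal L$ of linear maps, $\mathcal L|_T$ is the space of their restrictions to $T$, and $\mathcal Lv=\{\Phi v:\Phi\in\mathcal L\}$.

## II. Preliminaries on MR-LRCs

In this section, we recall the known construction and extract the geometric property used in the proofs.

### A. Maximal Recoverability

**Definition 1 (MR-LRCs [1], [3], [4]).** Let the coordinates of a $k$-dimensional linear code $\mathcal C\subseteq\mathbb F^n$ be partitioned into local groups $\Gamma_i$ of sizes $r_i+\delta_i-1$. The code is an MR-LRC with localities $r_i$ and local distances $\delta_i$ if

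1. its restriction to each $\Gamma_i$ has minimum distance at least $\delta_i$, and
2. every set of $k$ coordinates with at most $r_i$ elements in each $\Gamma_i$ is an information set.

Its number of global parities is $h=\sum_ir_i-k$.

**Theorem 1 ([1, Th. 2]).** *For $g$ local groups, any dimension $k\le\sum_ir_i$ and any prime power $q\ge\max_i\{g+1,r_i+\delta_i-1\}$, there is an MR-LRC over $\mathbb F_{q^r}$, where $r=\max_ir_i$.*

### B. Configurations

As in [4], [8], we work with differences of parity-check columns.

**Definition 2 (Configurations).** Consider $g$ *groups*, each consisting of $r+1$ *vertices* in $\mathbb F^K$. An *edge* is a difference of two vertices of one group. The *face* of a non-empty set $E$ of vertices of one group is the span of its edges. The groups form a $(g,r,K)$-configuration if, for all sets $E_1,E_2,\ldots$ from distinct groups with $\sum_i(|E_i|-1)\le K$, the sum of their faces has dimension $\sum_i(|E_i|-1)$.

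Thus faces from distinct groups span $\mathbb F^K$ once their dimensions add up to $K$ or more. In particular, a proper subspace contains edges of fewer than $K$ groups. Also $|\mathbb F|\ge g-K$ if $K\ge2$: modulo $K-2$ edges from distinct groups, the other groups give distinct points of $\mathbb F^2$.

**Lemma 1.** *Suppose that an MR-LRC over $\mathbb F$ has $g$ local groups with $r_i\ge r$ and $\delta_i\ge2$, whose localities add up to at most $k$. Then there is a $(g,r,K)$-configuration over $\mathbb F$ for every $K\le h$.*

*Proof.* Puncture these groups to $r_i+1$ coordinates and the other groups to $r_i$ coordinates. The other groups now contain at least $h$ coordinates, of which we puncture $h-K$.

On each chosen group the code is an $(r_i+1,r_i)$ MDS code, so after scaling it satisfies the all-ones check. Complete these $g$ checks to a parity-check matrix with $K$ more rows. As vertices, take $r+1$ columns of these $K$ rows from each chosen group.

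If $\sum_i(|E_i|-1)\le K$, then the complement of $\bigcup_iE_i$ contains an information set. The parity-check columns indexed by $\bigcup_iE_i$ are therefore independent. Subtracting one column of each $E_i$ from the others gives the claim. ∎

## III. Main Lower Bounds

In this section, we state the main theorem and derive its consequences. The proof occupies Sections IV–VI.

**Theorem 2.** *For every $0<\varepsilon<1/2$ there is a constant $C$ such that the following holds for all $g\ge C$ and $r\ge2$. Let $\mathcal C$ be an MR-LRC over $\mathbb F$ with dimension $k$ and $h$ global parities. Suppose that $g$ of its local groups have $r_i\ge r$ and $\delta_i\ge2$, and that their localities add up to at most $k$.*

1. *If $(\log g)^{r^C}\le\min\{g,h\}$, then $|\mathbb F|>g^{(1-\varepsilon)r}$.*
2. *If $(\log g)^{Cr}\le\min\{g,h\}$, then $|\mathbb F|>g^{(1/2-\varepsilon)r}$.*

Note that $C$ does not depend on $r$.

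**Corollary 1 (Smallest field size).** *Let $Q^*$ be the smallest field size of an MR-LRC with exactly $g$ local groups, all with locality $r\ge2$ and local distance $\delta\ge2$. Let $g\to\infty$, with $k\ge rg^{1-o(1)}$, $h\ge g^{\Omega(1)}$ and $\delta\le g^{1+o(1)}$.*

1. *If $r=(\log g)^{o(1)}$, then $Q^*=g^{(1+o(1))r}$.*
2. *If $r=O(\log g/\log\log g)$, then $Q^*=g^{\Theta(r)}$.*
3. *If $r\ge\log g/\log\log g$, then $Q^*\ge g^{\Omega(\log g/\log\log g)}$.*

*Proof.* The upper bounds follow from Theorem 1. For the lower bounds, apply Theorem 2 to $\lfloor k/r\rfloor$ groups. In Items 2 and 3, replace $r$ by $\min\{r,\lfloor c\log g/\log\log g\rfloor\}$ for a small constant $c>0$. ∎

For instance, $r=\lceil\log g/\log\log g\rceil$, $\delta=2$ and $h=\lceil\sqrt g\rceil$ give a rate tending to one and $Q^*=n^{\Theta(\log n/\log\log n)}$.

A linear code in $\mathbb F_{q^m}^{gr}$ is MSRD for $g$ blocks of length $r$ if it is MDS after every invertible $\mathbb F_q$-linear change of coordinates inside the blocks [1, Cor. 2].

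**Corollary 2 (MSRD codes).** *For such a code of dimension $k$, both items of Theorem 2 hold for $\mathbb F=\mathbb F_{q^m}$, with $\lfloor g/2\rfloor$ in place of $g$ and $\min\{k,gr-k\}$ in place of $h$.*

*Proof.* The dual of a linear MSRD code is MSRD [12, Th. 5], so we may assume that $k\ge gr/2$. Appending to each block the sum of its coordinates gives an MR-LRC. Apply Theorem 2 to $\lfloor g/2\rfloor$ of its groups. ∎

## IV. Points in General Position

In this section, we show that general position limits entropy. From now on $g$ is sufficiently large, $L=\log g$, and $Q=|\mathbb F|$ satisfies $g/2\le Q\le2^{L^2}$.

### A. Linked Pairs

Two distinct points are *$s$-linked* by a set $P$ of vectors if they have representatives whose difference is a combination of at most $s$ vectors of $P$. The next lemma is a Moore-bound argument, related to the bounds for two-query locally decodable codes [13].

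**Lemma 2.** *Let $P_1,P_2,\ldots$ be disjoint families of vectors such that any $3\ell s$ or fewer of all these vectors are independent. Let $Y$ be a set of $N$ points, and let $\mathcal M_i$ be a matching on $Y$ whose pairs are $s$-linked by $P_i$. Then $\sum_i|\mathcal M_i|\le3\ell sN^{1+1/\ell}$.*

*Proof.* Give colour $i$ to the pairs in $\mathcal M_i$, and put $\Delta=\sum_i|\mathcal M_i|/N$. We may assume that $\Delta>\ell$. Repeatedly deleting vertices of degree less than $\Delta$ leaves a non-empty multigraph. From one of its vertices $y_0$ there start at least $(\Delta-\ell)^\ell$ walks of length $\ell$ with distinct colours. Each is determined by its sequence of colours.

Consider the walks ending at a given point $y$. Rescale the representatives along a walk and add the differences. This gives a vector in $\langle y_0,y\rangle$ that is a combination of at most $\ell s$ of the given vectors, and involves every colour of the walk. All vectors obtained in this way lie in the span of two of them. By independence, their supports lie in the union of those two supports. Hence at most $2\ell s$ colours occur, and at most $(2\ell s)^\ell$ walks end at $y$. Therefore $\Delta-\ell\le2\ell sN^{1/\ell}$. ∎

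### B. Entropy of a Point

The next lemma is in the spirit of the supersaturation results in [14], but concerns very small samples in high dimension. Its second-moment step is the usual one for spread measures, see [15].

**Lemma 3.** *Let $L^5\le d\le g^{1/100}$, and let $Y$ be a set of at least $N=Qd^3$ points of $\mathbb F^d$. Then $2d^5$ independent uniform points of $Y$ fail to be in general position with probability at least $1/(5d)$.*

*Proof.* Replacing $Y$ by a random subset of size $N$ changes the probability by at most $4d^{10}/N=o(1/d)$. So assume that $|Y|=N$ and, for a contradiction, that the failure probability is less than $1/(4d)$. Put $\ell=\lceil\log N\rceil$, so that $3\ell^2\le d$.

Choose $y_1,\ldots,y_{d-1}$ independently and uniformly in $Y$. Let $F$ be their span, and choose $z$ uniformly among the points of $Y$ in $F$. Let $I$ be the support of $z$ with respect to $y_1,\ldots,y_{d-1}$, with $I=\varnothing$ if these are dependent.

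Modulo $d-2$ independent points there are only $Q+1$ points. Hence the probability that the $y_i$ are independent and $F$ contains fewer than $d^2$ points of $Y$ is at most $(Q+1)d^2/N$. It follows that $\Pr[|I|\ge2]\ge2/3$.

For each $i$, and any prescribed values of the $d-1$ points other than $y_i$,
$$\Pr[\text{these values occur and }i\in I]\le N^{-(d-1)}.\tag{1}$$
Indeed, the prescribed points span $F$, and the number of choices for $y_i$ is cancelled by the probability of choosing $z$.

*Case 1: $\Pr[|I|>\ell]\ge1/3$.* Let $E$ be the dependent set $\{y_1,\ldots,y_{d-1},z\}$, conditioned on this event. Let $G$ be a fixed set of $j\ge1$ points. If $j\le\ell$, then $G$ misses some $y_i$ with $i\in I$, so (1) gives $\Pr[G\subseteq E]\le3d^{j+1}N^{-j}$. If $j>\ell$, then $\Pr[G\subseteq E]\le3d^jN^{1-j}\le3(2d/N)^j$. Both bounds are at most $(3d^2/N)^j$.

Let $Y'$ contain each point of $Y$ independently with probability $p=d^5/N$. The variable $p^{-d}\Pr_E[E\subseteq Y']$ has mean $1$. If $E'$ is an independent copy of $E$, its second moment is
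$$\mathbb E\,p^{-|E\cap E'|}\le\mathbb E\sum_{G\subseteq E}p^{-|G|}\Pr[G\subseteq E']\le(1+3d^{-3})^d=1+o(1).$$
So with probability $1-o(1)$, the set $Y'$ contains $d$ dependent points and has size at most $2d^5$. This is a contradiction.

*Case 2: $\Pr[2\le|I|\le\ell]\ge1/3$.* By symmetry, this event occurs together with $1\in I$ with probability at least $2/(3d)$. Then $y_1$ and $z$ are $\ell$-linked by $P=(y_2,\ldots,y_{d-1})$.

Let $\nu(P)$ be the size of a largest matching of pairs $\ell$-linked by $P$. Its $2\nu(P)$ endpoints meet every such pair. By (1) and the uniformity of $y_1$, we get $2/(3d)\le4\,\mathbb E\nu(P)/N$.

Take $d^4$ independent copies of $P$. The sum of their matching numbers has mean at least $d^3N/6$. It is at most $2dN$ if all the points are in general position, by Lemma 2, and it is always at most $d^4N/2$. Thus $d^3/6\le2d+d^3/8$, which is false. ∎

We will use the standard information-theoretic form of de Finetti's theorem, see [16].

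**Lemma 4.** *Let $Z_1,Z_2,\ldots$ be an exchangeable sequence with more than $e_*+MD$ terms, and suppose that $H(Z_{e_*+1}\mid Z_1,\ldots,Z_{e_*})\le H_*$. There is an $e$ with $e_*\le e<e_*+MD$ and the following property. Put $\omega=(Z_1,\ldots,Z_e)$. The law of $(\omega,Z_{e+1},\ldots,Z_{e+D})$ has relative entropy at most $DH_*/M$ with respect to the law in which the last $D$ terms are drawn independently from the law of $Z_{e+1}$ given $\omega$.*

*Proof.* The numbers $H_e=H(Z_{e+1}\mid Z_1,\ldots,Z_e)$ are non-increasing. The relative entropy is $\sum_{i<D}(H_e-H_{e+i})\le D(H_e-H_{e+D})$. Average over $e=e_*+jD$ with $0\le j<M$. ∎

**Lemma 5.** *Let $L^5\le d\le g^{1/100}$, and let $Z_1,\ldots,Z_{d^{31}}$ be exchangeable with $H(Z_1)\le d^2$. Let $y_i=y(Z_i)$ be points of $\mathbb F^d$ that are always in general position. For some $e\le d^{30}$, the law $\mu$ of $y_{e+1}$ given $\omega=(Z_1,\ldots,Z_e)$ satisfies*
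$$\Pr\big[\mu(y_{e+1})<1/(Qd^7)\big]\le4/d^2,\qquad H(y_{e+1}\mid\omega)\le\log(Qd^7)+1.$$

*Proof.* Apply Lemma 4 with $e_*=0$, $D=d^{12}$ and $M=d^{18}$, followed by Pinsker's and Markov's inequalities. Outside a set of values of $\omega$ of probability $2/d^2$, it follows that $d^{12}$ independent samples from $\mu$ are in general position with probability at least $1/2$. Fix such a value.

Suppose that the points of mass less than $1/(Qd^7)$ have total mass more than $2/d^2$. Those of mass less than $Q^{-2d}$ contribute at most $Q^{-d}$. The others fall into at most $d^2$ classes, within which masses differ by a factor of at most $2$. One class $Y$ has mass at least $d^{-4}$. Hence $|Y|\ge Qd^3$, and $\mu$ is at least $1/(2d^4)$ times the uniform law on $Y$.

With probability $1-o(1)$, our samples then include $d^2$ independent batches of $2d^5$ uniform points of $Y$. By Lemma 3, one batch fails with probability $1-o(1)$. This contradiction proves the first inequality. The exceptional event contributes at most $4d^{-2}\log(Q^dd^2)\le1$ to the entropy, which proves the second. ∎

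### C. Counting Superregular Matrices

The following bound is what allows the locality to be almost logarithmic.

**Proposition 1.** *There are at most $2^{(p+p')L^{200}}$ superregular $p\times p'$ matrices over $\mathbb F$.*

*Proof.* Put $d=\lceil L^5\rceil$. The *border* of a matrix consists of its first $d$ rows and first $d^{30}$ columns.

Consider a random superregular matrix with at least $d$ rows and $d^{31}$ columns, whose law is invariant under row and column permutations. Restrict it to its first $d$ rows and apply Lemma 5 to the columns. Given the first $e$ of them, the next has entropy at most $\log(Q^2d^7)+1\le3L^2$. By symmetry and the chain rule, each of its entries has entropy at most $3L^{-3}$ when the other entries are also given. The most likely value of a variable is wrong with probability at most its entropy. Hence every entry of the matrix can be guessed from the border, with error probability at most $3L^{-3}$.

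We now correct these errors. Let $f(p,p')$ be the logarithm of the number to be bounded. We use induction on $p+p'$, and may assume that $p\le p'$. The bound is trivial if $p\le L^{190}$.

Otherwise let $M$ be a uniformly random superregular matrix, and put $c=\lfloor p/8\rfloor$. Cover the rows by nine blocks of $c$ rows. Write a block as $(M_1\mid M_2)$, where $M_1$ consists of the first $c$ columns. Both $M_2$ and $M_1^{-1}M_2$ are superregular and have invariant laws, so their entries can be guessed from their borders.

Corresponding columns of these two matrices form a codeword of $\{(M_1x,x):x\in\mathbb F^c\}$, which has minimum distance $c+1$. Given $M_1$, the column is therefore recovered unless more than $c/2$ of the guesses are wrong. Call a column of $M$ *bad* if this happens in some block. This has probability at most $108L^{-3}$, so at least half of all matrices have at most $p'/10$ bad columns.

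Such a matrix is determined by the eighteen borders, a set of $\lfloor p'/4\rfloor$ columns containing the first $c$ and the bad ones, and the submatrix on this set. Therefore
$$f(p,p')\le f(p,\lfloor p'/4\rfloor)+p'L^{190},$$
which completes the induction. ∎

## V. Random Quotients of a Configuration

In this section, we bound the description length of a random quotient map from below and from above. We then prove Item 2 of Theorem 2 for large $r$.

### A. Parameters and Levels

Let $\theta=(1-\varepsilon)r$ for Item 1 and $\theta=(1/2-\varepsilon)r$ for Item 2. Assume for a contradiction that $Q\le g^\theta$. Put
$$\eta=\varepsilon/20,\quad b=\lceil10r^2/\eta^2\rceil,\quad J=\lceil r/\eta\rceil+1,\quad d_j=\Lambda^{34j+1},\quad K=d_J.$$
Here $\Lambda=\lceil L^{300}\rceil$ for Item 2, and $\Lambda=\lceil L^{r^A}\rceil$ for Item 1, where $A=A(\varepsilon)\ge9$ is a large constant. For $C$ large enough, the hypotheses of Theorem 2 give
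$$r\le L,\qquad K\le h,\qquad K^{100}\le g^\eta,\qquad\text{and, in Item 1,}\quad r^A\log K\le L.\tag{2}$$
Fix a $(g,r,K)$-configuration from Lemma 1. Then $g/2\le Q\le2^{L^2}$, as required in Section IV.

For $0\le j\le J$, the *experiment of level $j$* draws groups uniformly without replacement and labels the vertices $p_0,\ldots,p_r$ of each at random. We call $p_1-p_0$ the *first edge*. Fewer than $g/2$ groups will ever be drawn. They are used as follows.

1. Let $U$ be the quotient of $\mathbb F^K$ by the first edges of $K-d_j$ groups.
2. Identify $U$ with $\mathbb F^{d_j}$, using the first edges of $d_j$ more groups as a basis. For each later group, let $Z$ list the coordinates of $p_1-p_0,\ldots,p_r-p_0$. These lists are exchangeable.
3. The *seed* $\omega$ consists of the lists of the next $e_j$ groups. Let $\mu_j$ be the law of the next first edge given $\omega$ alone.
4. The *steps* $x_1,\ldots,x_D$ are the first edges of the next $D=d_j-b$ groups. Let $\pi:U\to\mathbb F^b$ be the linear map that kills the steps and sends the first $b$ basis vectors to the unit vectors.

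For a point $y$ of $\mathbb F^b$, define
$$a(y)=-\log_g\mu_j\{v:\langle\pi v\rangle=y\},\qquad Y_\lambda=\{y:a(y)\le\lambda\}.$$
Let $a_j=a(\langle\pi x\rangle)\ge0$, where $x$ is the first edge of one more group.

We take $e_0$ from Lemma 5. Projection can only increase the mass of a point, so
$$\Pr[a_0>\theta+\eta]\le4/\Lambda^2,\qquad\mathbb Ea_0\le\theta+\eta.\tag{3}$$

By Definition 2, any number of lists, together with the steps, form a superregular matrix. By Proposition 1, $e\ge d_j$ lists thus have entropy at most $\Lambda e$. For $j\ge1$, we take $e_j$ from Lemma 4 with $e_*=2\Lambda d_j$, $H_*=\Lambda$ and $M=\Lambda^3$. The seed and steps are then within relative entropy $D/\Lambda^2$ of the model in which the steps are independent samples from $\mu_j$.

At every level $e_j\le\Lambda^{30}d_j$. By Proposition 1 again, the seed and steps, and hence all the sets $Y_\lambda$, can be specified with
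$$\Lambda^{31}d_j=d_{j+1}/\Lambda^3\ \text{ bits}.\tag{4}$$

Two consecutive levels can be run together. Perform the experiment of level $j+1$. Factor out also its first $d_{j+1}-d_j$ steps, keep the remaining steps, and draw new groups for a basis and a seed. This is an experiment of level $j$ with the same final quotient.

From now on, $U$, $\omega$, $D$ and $x_1,\ldots,x_D$ refer to level $j+1$. The function $a$, the sets $Y_\lambda$ and the coordinates on the target of $\pi:U\to\mathbb F^b$ refer to level $j$. The groups in $\omega$ are called *windows*. Given the experiment of level $j$, each window is a uniformly random unused group with randomly labelled vertices.

### B. A Lower Bound on Description Length

Let $F=\ker\pi$, and define the *weight* of step $s$ by
$$c_s=-\log_g\mu_{j+1}\big(F\setminus\langle x_{s'}:s'\ne s\rangle\big).$$
The measured set is $\mathbb F^*x_s+\langle x_{s'}:s'\ne s\rangle$. Enlarge it by adding one more first edge to the span. Exchangeability then shows that $c_s$ stochastically dominates $a_{j+1}$.

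For a set $S$ of steps, let $\Sigma_S=(\omega,S,(x_s)_{s\notin S})$, and let $\kappa_S$ be the prefix Kolmogorov complexity of $F$ given $\Sigma_S$ [17]. The condition also includes all non-random data, such as the table of the sets $Y_\lambda$ for each possible seed and steps of level $j$. We only use Kraft's inequality, and that an explicit description bounds $\kappa_S$ from above.

**Lemma 6.** *There is a random variable $\xi\ge0$ with $\mathbb E\xi\le D/\Lambda^2+1$ such that, for all $S$,*
$$\kappa_S\ge L\sum_{s\in S}(c_s-\eta)-\xi.$$

*Proof.* First let the steps be independent samples from $\mu_{j+1}$, and fix $\Sigma_S$. Let $x$ and $x'$ be two bases of a space $F$ that agree outside $S$. The change of basis has a non-zero determinant. Hence there is a permutation $\sigma$ of $S$ such that $x'_{\sigma(s)}\in F\setminus\langle x_{s'}:s'\ne s\rangle$ for all $s\in S$.

Summing over $x'$, the probability that the steps span $F$ is at most $|S|!\prod_{s\in S}g^{-c_s}$, where the weights may be computed from any such basis $x$. Define
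$$\Xi=1+\sum_{S\ne\varnothing}D^{-3|S|}\,2^{-\kappa_S}\prod_{s\in S}g^{c_s},$$
with $\Xi=1$ if the steps are linearly dependent. Kraft's inequality gives $\mathbb E\,\Xi\le1+\sum_{S\ne\varnothing}D^{-2|S|}\le2$.

Under the true law, Jensen's inequality bounds $\mathbb E\log\Xi$ by the relative entropy plus $\log2$. Take $\xi=\log\Xi$ and use $D^3\le g^\eta$. ∎

### C. Short Lists

For a window, put $v_i=p_i-p_{i-1}$ for $1\le i\le r$, and $v_0=p_0-p_r$. Let $V_i$ be the face of $\{p_0,\ldots,p_i\}$. The vectors $\pi v_0,\ldots,\pi v_r$ add up to zero, and any $r$ of them are independent. So *the points $\langle\pi v_0\rangle,\ldots,\langle\pi v_r\rangle$ determine $\pi|_{V_r}$ up to a scalar.*

For a subspace $T\subseteq\mathbb F^b$, let $Y_\lambda(T)$ consist of the points of $Y_\lambda$ outside $T$ that have the same image modulo $T$ as another point of $Y_\lambda$. For $2\le i\le r$, the $i$ points
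$$\langle\pi(p_i-p_l)\rangle,\qquad0\le l<i,\tag{5}$$
are distinct and have the same non-zero image modulo $\pi V_{i-1}$. Hence $\langle\pi v_i\rangle\in Y_\lambda(\pi V_{i-1})$ whenever it and another of these points lie in $Y_\lambda$.

Call a window *regular* if $|Y_\lambda(\pi V_i)|\le g^{\lambda-1+2\eta}$ for all $1\le i<r$ and all multiples $\lambda$ of $\eta$ in $[0,2r/\eta]$.

**Lemma 7.** *The following hold.*

1. *$|Y_\lambda|\le g^\lambda$, and a proper subspace of $\mathbb F^b$ contains at most $g^{\lambda-1+\eta}$ points of $Y_\lambda$.*
2. *A window is regular with probability at least $1-g^{-\eta/2}$.*

*Proof.* 1) Each point of $Y_\lambda$ has mass at least $g^{-\lambda}$. A proper subspace contains edges of fewer than $K$ groups, whichever groups were drawn before. Its mass is therefore at most $2K/g\le g^{\eta-1}$.

2) Condition on the experiment of level $j$, and label the vertices of all unused groups. For each such group, $Y_\lambda(\pi V_i)$ splits into classes of at least two points with a common image modulo $\pi V_i$. So it carries a matching of size at least $|Y_\lambda(\pi V_i)|/3$ whose pairs are $r$-linked by $\{\pi(p_l-p_0):1\le l\le i\}$.

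Any $b$ of these vectors, taken over all unused groups, are independent. Lemma 2 with $\ell=\lceil2r/\eta^2\rceil$ bounds the sum of the sizes $|Y_\lambda(\pi V_i)|$ by $3bg^{\lambda+\eta}$. The mean size is thus at most $6bg^{\lambda-1+\eta}$. Now apply Markov's inequality and a union bound. ∎

### D. Proof of Item 2

Item 1 implies Item 2 for bounded $r$, after enlarging $C$. We may therefore assume that $(2+\ln r)/r\le\varepsilon/2$.

Put $\alpha_j=\mathbb Ea_j$. We show that $\alpha_j\le\theta+\eta$ implies $\alpha_{j+1}\le\alpha_j-\varepsilon$. By (3), this gives the contradiction $\alpha_J<0$.

The faces $V_r$ of $\lceil d_{j+1}/r\rceil$ windows span $U$. We describe $\pi$ by giving the sets $Y_\lambda$ and then, for each of these windows, the points $\langle\pi v_1\rangle,\ldots,\langle\pi v_r\rangle,\langle\pi v_0\rangle$ and one scalar.

For a point $y=\langle\pi v_i\rangle$, we give the least multiple $\lambda\ge a(y)$ of $\eta$, followed by the position of $y$ in $Y_\lambda$. We use the shorter list $Y_\lambda(\pi V_{i-1})$ instead when $i\ge2$, the window is regular, $a(y)\le r/\eta$, and $y$ is not the unique minimizer of $a$ among the points (5). Those points are exchangeable. By Lemma 7 and Markov's inequality, the shorter list is therefore used with probability at least $1-1/i-2\eta$.

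In units of $L$ bits, the expected cost of a window is at most
$$(r+1)(\alpha_j+4\eta)+\theta-\sum_{i=2}^r\Big(1-\frac1i-2\eta\Big)\le(r+1)\alpha_j+\theta-r+1+\ln r+8\eta r.$$
Compare this with the expectation of Lemma 6 for the set of all steps. The cost (4), the term $\xi$ and the rounding contribute $o(DL)$ bits. Dividing by $DL$ gives
$$\alpha_{j+1}\le\alpha_j-1+\frac{\alpha_j+\theta+1+\ln r}{r}+10\eta\le\alpha_j-2\varepsilon+\frac{2+\ln r}{r}+\frac\varepsilon2\le\alpha_j-\varepsilon.\qquad∎$$

## VI. The Sharp Exponent

In this section, we prove Item 1. Instead of paying for a scalar in each window, we study the linear space of maps that the points leave undetermined. Exponents written $r^{O(1)}$ depend on $\varepsilon$ but not on $A$. We choose $A$ last, so that $\Lambda$ exceeds all the quantities $\exp(r^{O(1)})$ that occur.

### A. Fixing an Outcome

Put $\rho_j=(10r^2)^{j-J-1}\ge\exp(-r^{O(1)})$. Let $\lambda_j\ge0$ be the least multiple of $\eta$ with $\Pr[a_j>\lambda_j]\le\rho_j$. By (3), $\lambda_0\le\theta+2\eta\le r$. Hence there is a first $j<J$ with $\lambda_{j+1}\ge\lambda_j$. We use levels $j$ and $j+1$, and set
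$$\lambda=\lambda_j\le(1-\varepsilon)r+2\eta,\qquad Y=Y_\lambda,\qquad\rho=\rho_{j+1}.$$
Since $Y$ is non-empty, Lemma 7 gives $\lambda\ge1-\eta$.

Call a step *good* if $c_s>\lambda-\eta$. This has probability at least $\rho$. So with probability at least $\rho/2$ there are at least $\rho D/2$ good steps.

Call a window *good* if it is regular and $\pi$ maps all its edges into $Y$. This fails with probability at most $r^2\rho_j+g^{-\eta/2}\le\rho/8$. So at least half of the windows are good, except with probability $\rho/4$. Also, $\xi\le8\,\mathbb E\xi/\rho$ except with probability $\rho/8$.

Fix an outcome with all three properties. It has at least $\Lambda D$ good windows. Put $u_0=\lceil D/\Lambda\rceil\ge\Lambda$. By Lemma 6 and (4), for every set $S$ of good steps, any description of $\pi$ from $\Sigma_S$ and $Y$ has at least
$$(\lambda-2\eta)|S|L-u_0\ \text{ bits}.\tag{6}$$

### B. Spaces of Linear Maps

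Let $\mathcal H_S$ be the space of linear maps $U\to\mathbb F^b$ that kill all steps outside $S$. It contains $\pi$, has dimension $b(|S|+b)$, and is determined by $\Sigma_S$. Throughout this subsection, $u\ge u_0$.

**Lemma 8.** *Let $U'$ be the quotient of $U$ by some steps and by one face from each of some windows, with $d'=\dim U'\ge3rbu$. Let $\mathcal M$ be a space of maps $U'\to\mathbb F^b$ with $\dim\mathcal M\ge td'-2bu-b^2$, for an integer $1\le t\le b$. Choose a face $T_i$ of dimension $\tau\ge1$ in every other window $i$. Then $\dim\mathcal M|_{T_i}\ge\tau t$, with at most $d'$ exceptions.*

*Proof.* Otherwise $\lceil d'/\tau\rceil$ exceptional faces span $U'$. Then $\dim\mathcal M\le(\tau t-1)(d'/\tau+1)\le td'-3bu+rb$, which contradicts the hypothesis. ∎

Now let $\mathcal S$ be a set of at least $u$ steps, and let $X$ be a set of windows with chosen faces $T_i$ of dimension $\tau$. For a space $\mathcal L$ of maps containing $\pi$, and for $S\subseteq\mathcal S$ and $W\subseteq X$, define
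$$\mathcal L(S,W)=\{\Phi\in\mathcal L\cap\mathcal H_S:\ \Phi|_{T_i}\in\mathbb F\,\pi|_{T_i}\text{ for all }i\in W\}.$$
Let $S_x$ be the set obtained from a Poisson number, with mean $x$, of uniform draws from $\mathcal S$. Define $W_y\subseteq X$ in the same way, independently.

The next lemma is a finite analogue of the stationarity lemma for secant varieties, which goes back to Ådlandsvik, see [18]. Put $\gamma=\varepsilon/(4r)$.

**Lemma 9.** *There is $B_0=r^{O(1)}$ with the following property. If $\mathbb E\dim\mathcal L(S_u,W_w)\ge\gamma u$, then there are an integer $1\le t\le b$, subsets $\mathcal S'\subseteq\mathcal S$ and $X'\subseteq X$, and a space $\mathcal L'\subseteq\mathcal L\cap\mathcal H_{\mathcal S'}$ containing $\pi$, such that*
$$|\mathcal S'|\ge|\mathcal S|/B_0,\qquad|X'|\ge|X|\exp(-B_0|\mathcal S|/u),$$
$$\dim\mathcal L'\ge t|\mathcal S'|-2bu,\qquad\dim\mathcal L'|_{T_i}<tu/w+1\quad(i\in X').\tag{7}$$

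*Proof.* For given $S$ and $W$, put
$$t_s=\dim\mathcal L(S\cup\{s\},W)-\dim\mathcal L(S,W)\in[0,b],\qquad\phi_i=\dim\mathcal L(S,W)|_{T_i}\in[1,\tau b].$$
Adding $i$ to $W$ lowers the dimension by $\phi_i-1$. Say that $s$ *disturbs* $i$ if adding $s$ to $S$ increases $\phi_i$.

Let $s$ and $i$ be uniform and independent. The function $f(x,y)=\mathbb E\dim\mathcal L(S_x,W_y)$ has partial derivatives $\mathbb Et_s$ and $-\mathbb E(\phi_i-1)$. Put $x_0=\gamma u/(4b)$. For $0\le x\le x_0$ we have $f(x,0)\le b(x+b)\le\gamma u/2$ and $f(x+u,w)\ge\gamma u$.

Choose $x\in[0,x_0]$ and $z\in[0,1]$ uniformly, and let $(S,W)=(S_{x+zu},W_{zw})$. Integrating over $z$ gives
$$\mathbb E\,[ut_s-w(\phi_i-1)]\ge\gamma u/2.$$
So $ut_s>w(\phi_i-1)$ with probability at least $\gamma/(2b)$. Integrating instead the derivative of $\mathbb E\phi_i$ over $x$ shows that $s$ disturbs $i$ with probability at most $\tau b/x_0$.

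By Markov's inequality and the Poisson tail bound, we can fix $(S,W)$ with $|S|\le2u$ such that

- at least a fraction $\gamma/(4b)$ of the pairs $(s,i)$ satisfy $ut_s>w(\phi_i-1)$, and
- $s$ disturbs $i$ for at most a fraction $r^{O(1)}/u$ of the pairs.

For some $1\le t\le b$, the sets $\mathcal S^*=\{s:t_s=t\}$ and $X^*=\{i:w(\phi_i-1)<ut\}$ then both have density at least $\gamma/(4b^2)$. Half of the windows in $X^*$ are disturbed by at most $\beta=r^{O(1)}|\mathcal S|/u$ steps, and $\beta\le|\mathcal S^*|/10$. A random half of $\mathcal S^*$ avoids $\beta$ given steps with probability at least $3^{-\beta}$. So some half $\mathcal S^{**}$ disturbs no member of a set $X'\subseteq X^*$ with $|X'|\ge3^{-\beta}|X^*|/2$.

Take $\mathcal S'=S\cup\mathcal S^{**}$ and $\mathcal L'=\sum_{s\in\mathcal S^{**}}\mathcal L(S\cup\{s\},W)$. Evaluating at the steps in $\mathcal S^{**}$ gives $\dim\mathcal L'\ge t|\mathcal S^{**}|\ge t|\mathcal S'|-2bu$. For $i\in X'$, every summand has the same restriction to $T_i$, of dimension $\phi_i$. ∎

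When $u\le\tau w$, the upper bound in (7) meets the lower bound of Lemma 8. This rigidity makes the restrictions cheap to describe, however many windows there are.

**Lemma 10.** *In the conclusion of Lemma 9, suppose that $u\le\tau w$, $3rbu\le|\mathcal S'|\le r^{O(1)}u_0$ and $|X'|\ge10|\mathcal S'|$. Put $\mathcal F_i=\mathcal L'|_{T_i}$. There is $X''\subseteq X'$ with $|X''|\ge|X'|/2$ such that the space*
$$\mathcal L''=\{\Phi\in\mathcal L\cap\mathcal H_{\mathcal S'}:\ \Phi|_{T_i}\in\mathcal F_i\text{ for all }i\in X''\}$$
*can be described with $5r^4b^4uL$ bits, given $\mathcal L$ and $\Sigma_S$ for any $S\subseteq\mathcal S'$. It contains $\mathcal L'$ and satisfies (7) for $i\in X''$.*

*Proof.* By (7), $\dim\mathcal F_i\le\tau t$. Choose $I\subseteq X'$ such that $d'=|\mathcal S'|+b-\tau|I|$ lies in $[3rbu,4rbu]$. The maps in $\mathcal H_{\mathcal S'}$ that vanish on all $T_i$ with $i\in I$ are the maps on a quotient of $U$ of dimension $d'$.

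Let $\mathcal M$ consist of those among them with $\Phi|_{T_i}\in\mathcal F_i$ for all $i\in X'$. Then
$$\dim\mathcal M\ge\dim\mathcal L'-\tau t|I|\ge td'-2bu-b^2.$$
By Lemma 8, $\mathcal M|_{T_i}=\mathcal F_i$ for all but $d'$ of the windows in $X'\setminus I$. Let $X''$ be the set where equality holds.

At most $bd'$ of the conditions cut out $\mathcal M$. Each of their spaces $\mathcal F_i$ is given by $(rb)^2$ field elements, for a total of at most $4r^4b^4uL$ bits. The space $\mathcal M$ then determines $\mathcal F_i$ for all $i\in X''$, and at most $\dim\mathcal H_{\mathcal S'}$ of these conditions cut out $\mathcal L''$.

It remains to name $\mathcal S'$, $I$ and the windows used for cutting. These are $r^{O(1)}u_0$ indices of $O(\log K)$ bits each, which cost at most $u_0L$ bits by (2). The last statement follows from the definition of $\mathcal L''$. ∎

### C. Proof of Item 1

Put
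$$r'=\min\{r,\lceil4/\varepsilon\rceil\},\qquad R=r'^2-1,\qquad B=\lceil B_0+20r^4b^4/\eta\rceil,\qquad u_\nu=B^\nu u_0.$$
Note that $R$ is bounded in terms of $\varepsilon$. Start with a set $\mathcal S_0$ of $B^{2R+2}u_0$ good steps, the set $X_0$ of good windows, and the space $\mathcal L_0$ of all linear maps $U\to\mathbb F^b$.

In round $\nu=0,1,\ldots,R$, we apply Lemmas 9 and 10 to $(\mathcal S_\nu,X_\nu,\mathcal L_\nu)$ with $u=u_\nu$. We call the output $(\mathcal S_{\nu+1},X_{\nu+1},\mathcal L_{\nu+1})$, and the resulting integer $t_\nu$. The faces are chosen as follows.

- In round $0$, $T_i$ is the whole face $V_r$ of window $i$, and $u=(r-\varepsilon/4)w$.
- Let $f_0,\ldots,f_{r'}$ be the consecutive edges of the cycle $p_0,p_1,\ldots,p_{r'},p_0$ in a window. In round $\nu\ge1$, $T_i$ is spanned by the edge $f_{\nu\bmod(r'+1)}$ of window $i$, and $u=(1-1/r)w$.

The size hypotheses hold throughout. Indeed, $|\mathcal S_\nu|,|\mathcal S_{\nu+1}|\ge Bu_\nu$. The set of windows shrinks by a factor $\exp(r^{O(1)})$ in total, so it always has more than $20D$ elements. Adding up the costs in Lemma 10, $\mathcal L_\nu$ can be described with $\eta u_\nu L/2$ bits.

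We check the remaining hypothesis of Lemma 9. Let $S\subseteq\mathcal S_\nu$ and $W\subseteq X_\nu$. We describe $\pi$ by giving $\mathcal L_\nu$, then each $i\in W$ together with $\pi|_{T_i}$ up to a scalar, and finally the position of $\pi$ in $\mathcal L_\nu(S,W)$. If a window costs $\chi L$ bits, then (6) yields
$$\theta\dim\mathcal L_\nu(S,W)\ge(\lambda-2\eta)|S|-\chi|W|-\eta u.$$
Since $\mathbb E|S_u|\ge u-u^2/(2|\mathcal S_\nu|)\ge(1-\eta/r)u$ and $\mathbb E|W_w|\le w$, we obtain
$$\theta\,\mathbb E\dim\mathcal L_\nu(S_u,W_w)\ge(\lambda-4\eta)u-\chi w.\tag{8}$$
It suffices to show that the right-hand side is at least $\varepsilon u/4$.

*Round 0.* The point $\langle\pi v_1\rangle$ lies in $Y$. For $2\le l\le r$, the point $\langle\pi v_l\rangle$ lies in $Y_\lambda(\pi V_{l-1})$. The point $\langle\pi v_0\rangle$ lies in $Y$ and in the proper subspace $\pi V_r$, which is known by then. By regularity and Lemma 7, we may take $\chi=(r+1)\lambda-r+3\eta r$. The right-hand side of (8) is then at least
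$$w\,(r-\lambda-\varepsilon r/4-7\eta r)\ge wr\,(3\varepsilon/4-8\eta)\ge\varepsilon u/4.$$

After any round $\nu$, Lemma 8 applies to $\mathcal L_{\nu+1}$, viewed on the quotient of $U$ by the steps outside $\mathcal S_{\nu+1}$. It gives the following statement.

$(*)$ *For any choice of faces $T_i$ of a common dimension $\tau$, some $i\in X_{\nu+1}$ has $\dim\mathcal L_{\nu+1}|_{T_i}\ge\tau t_\nu$.*

For $\nu=0$, statements $(*)$ and (7) give $rt_0<(r-\varepsilon/4)t_0+1$, that is, $t_0<4/\varepsilon$. Consequently, every edge $f$ of a window in $X_1$ satisfies $\dim\mathcal L_1f\le rt_0<b$.

*Rounds $\nu\ge1$.* Let $f$ span $T_i$. The point $\langle\pi f\rangle$ lies in $Y$ and in $\mathcal L_\nu f$. This subspace is known, and it is proper because $\mathcal L_\nu\subseteq\mathcal L_1$. By Lemma 7, we may take $\chi=\lambda-1+2\eta$. The right-hand side of (8) is then at least
$$w\,(1-\lambda/r-6\eta)\ge w\,(\varepsilon-7\eta)\ge\varepsilon u/4.$$
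Now $(*)$ and (7) give $t_\nu<(1-1/r)t_\nu+1$, that is, $t_\nu<r$.

All rounds can therefore be carried out. Since $\mathcal L_{\nu+1}\subseteq\mathcal L_\nu$, applying $(*)$ to the faces of round $\nu-1$ shows that $t_\nu\le t_{\nu-1}$. Hence
$$r'>t_1\ge t_2\ge\cdots\ge t_R\ge1.$$
Split the rounds $1,\ldots,R$ into $r'-1$ blocks of $r'+1$ consecutive rounds. There are at most $r'-2$ strict decreases, so on some block $t_\nu$ has a constant value $t<r'$.

Let $\mathcal L$ be the space at the end of this block. By (7), every remaining window satisfies
$$\dim\mathcal Lf_l\le t,\qquad l=0,1,\ldots,r'.$$
By $(*)$, one of them also satisfies $\dim\mathcal L|_{V_{r'}}\ge r't$. The edges $f_1,\ldots,f_{r'}$ form a basis of $V_{r'}$. Hence the injective map
$$\mathcal L|_{V_{r'}}\longrightarrow\mathcal Lf_1\times\cdots\times\mathcal Lf_{r'}$$
is onto. Since $f_0=-(f_1+\cdots+f_{r'})$, the space $\mathcal Lf_0$ contains every $\mathcal Lf_l$. As $\pi\in\mathcal L$, it contains the independent vectors $\pi f_1,\ldots,\pi f_{r'}$. Thus $t\ge r'$, a contradiction. This proves Item 1 and completes the proof of Theorem 2. ∎

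## VII. Comparisons with Known Bounds

In this section, we compare Theorem 2 with Theorem 1 and with the lower bound of [8]. Table I assumes one local parity per group, a rate bounded away from zero, and $h=g^{\Omega(1)}$.

**Table I. Field sizes of linear MR-LRCs with $\delta=2$**

| Locality | Construction [1] | Lower bound [8] | Theorem 2 |
|---|---|---|---|
| $r=(\log g)^{o(1)}$ | $g^{(1+o(1))r}$ | $g^{1+o(1)}$ | $g^{(1-o(1))r}$ |
| $r=o(\log g/\log\log g)$ | $g^{(1+o(1))r}$ | $g^{1+o(1)}$ | $g^{(1/2-o(1))r}$ |
| $r=\Theta(\log g/\log\log g)$ | $g^{(1+o(1))r}$ | $g^{1+o(1)}$ | $g^{\Omega(r)}$ |
| $r\ge\log g$ | $g^{(1+o(1))r}$ | at most $O(gr^2)$ | $g^{\Omega(\log g/\log\log g)}$ |

Some lower bound on $h$ is needed in Theorem 2, since the exponent $h$ is achievable when $h<r$ [5], [6]. Theorem 2 needs only $h\ge(\log g)^{Cr}$ to obtain a constant fraction of the exponent $r$. It is also stated for unequal localities and local distances, which is the setting of [1].

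## VIII. Conclusion

We have shown that, with many global parities and a rate bounded away from zero, the exponent of the field size in [1] is asymptotically optimal for $r=(\log g)^{o(1)}$. It is optimal up to a constant factor for $r=O(\log g/\log\log g)$. Linear MR-LRCs therefore need quasi-polynomial fields in general, even with a single local parity per group.

We have not proved the bound $g^{\Omega(r)}$ for all $r$. Each level of our argument adds only a constant to the exponent and multiplies the required number of global parities by a polylogarithmic factor. For larger localities, a gap thus remains between our quasi-polynomial bound and the exponential constructions. Theorem 2 also says nothing about non-linear codes or a constant number of global parities. For very low rates, it gives a bound in terms of $k/r$ rather than the number of local groups.
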